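\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\tw}[2]{{}_{#1}#2}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spin}{\operatorname{Spin}}
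\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title[Essential dimension at the characteristic]{The essential $p$-dimension
of a connected linear group in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11E72, 20G10, 14L30}
\keywords{Linear algebraic group, essential dimension, bad characteristic,
restricted Lie algebra, wild ramification}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of
characteristic $p>0$. The inequality of Gille and Reichstein, and its
refinement by Ofek, bound the essential dimension of $G$ at primes
$l\ne p$. We treat the prime $l=p$. Every subgroup scheme $\mu_p^r\subset G$
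gives a lower bound on $\ed(G;p)$. If some twist of $\Lie(G)$ over a
$p$-closed field has no nonzero nilpotent elements, then $\ed(G;p)$ equals
the best of these bounds or exceeds it by one, and we determine which case
occurs. For example, $\ed(E_8;3)=22$ in characteristic $3$, while
$\ed(\Spin_{11})=6$ and $\ed(\Spin_{12})=7$ in characteristic $2$. The last
two values are larger than in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field, $G$ a linear algebraic $k$-group
and $\alpha$ a $G$-torsor over a field $K\supset k$. The essential dimension
$\ed(\alpha)$ is the least transcendence degree over $k$ of a subfield to
which $\alpha$ descends. If we may first make a finite extension of $K$ of
degree prime to a given prime $l$, we obtain $\ed(\alpha;l)$. The maxima of
these numbers over all $K$ and $\alpha$ are denoted by $\ed(G)$ and
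$\ed(G;l)$; see~\cite{Me} for a survey. Our starting point is the following
inequality.

\begin{thm}\label{thm.GR} {\rm (\cite[Theorem 1.2]{GR})}
Let $G$ be connected reductive and let $H\subset G$ be a finite abelian
subgroup of order not divisible by $\Char(k)$. Then
$\ed(G)\ge \rank H-\rank C_G(H)^0$. If $H$ is an $l$-group, the same bound
holds for $\ed(G;l)$.
\end{thm}

Much stronger bounds on $\ed(G;l)$ are now available. Let $H\simeq\mu_l^r$ be
a subgroup scheme of $G$, with character group $H^*$ and centralizer $C$. For
$\chi\in H^*$ let $d(\chi)$ be the greatest common divisor of the dimensions
of the representations of $C$ on which $H$ acts by $\chi$. Put
\[ R(H)=\min\bigl(d(\chi_1)+\dots+d(\chi_r)\bigr),\qquad
   \delta(H)=R(H)-\dim C, \]
where the minimum is over the bases $\chi_1,\dots,\chi_r$ of $H^*$. Recall
that a field is \emph{$l$-closed} if the degrees of its finite extensions are
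powers of $l$. Theorems of Ofek~\cite[Theorem 1.2]{Of} and
Merkurjev~\cite[Theorem 6.2]{Me} combine to give
\begin{equation}\label{e.tame}
\ed(G;l)\ge\delta(H),
\end{equation}
provided that $l\ne\Char(k)$ and $C$ has an anisotropic torsor over an
$l$-closed field; see~\cite[Proposition 4.1]{GOY}. Gu, Ofek and Yu used this
to finish the computation of $\ed(G;l)$ for simple groups when
$l\neq\Char(k)$. They conjectured that \eqref{e.tame} is an equality for
suitable $H$ \cite[Conjecture 4.7]{GOY}.

All of these statements exclude $l=\Char(k)$. At this prime
Theorem~\ref{thm.GR} is false, as $(\bbZ/l\bbZ)^r\subset\SL_2$ shows.
Merkurjev's bound for central $H$ remains valid. There are also results for
particular families, notably those of Babic--Chernousov~\cite{BC} on
orthogonal groups, of Totaro~\cite{To} on spin groups, and of
McKinnie~\cite{McK} and Baek~\cite{Ba} on groups of type $A$.

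In this paper we prove a lower bound at the characteristic for an arbitrary
reductive group, and an exact formula under an anisotropy hypothesis.
From now on $\Char(k)=p>0$, $G$ is connected reductive and $\fg=\Lie(G)$.
Three definitions are needed.

\smallskip
(i) Let $H\simeq\mu_p^r\subset G$ and let $\beta$ be a $C_G(H)$-torsor over a
$p$-closed field. The twist $\tw{\beta}{\fg}$ is the sum of its weight spaces
$\tw{\beta}{\fg}_\chi$ for $H$. Let $\nu_\chi(\beta)$ be the largest
dimension of a subspace of $\tw{\beta}{\fg}_\chi$ consisting of nilpotent
elements, and set $\nu(H)=\min_\beta\sum_{\chi\ne0}\nu_\chi(\beta)$.

\smallskip
(ii) A torsor $\alpha$ under $G$, or under a subgroup of $G$, is
\emph{strongly anisotropic} if $\tw{\alpha}{\fg}$ has no nonzero nilpotent
elements. For semisimple groups in characteristic zero this is the same as
being anisotropic.

\smallskip
(iii) We set $\varepsilon(G)=1$ if $\tw{\alpha}{G}$ has a rational point of
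order $p$ for every $G$-torsor $\alpha$ over a $p$-closed field. Otherwise
$\varepsilon(G)=0$.

\begin{thm}\label{thm.main}
Let $G$ be a connected reductive group over an algebraically closed field of
characteristic $p>0$.

\smallskip
(a) For every subgroup scheme $H\simeq\mu_p^r$ of $G$,
\[ \ed(G;p)\ge\delta(H)-\nu(H). \]

(b) If $G$ has a strongly anisotropic torsor over a $p$-closed field, then
\[ \ed(G;p)=\varepsilon(G)+\max_H\,\bigl(\delta(H)-\nu(H)\bigr), \]
where $H$ ranges over the subgroup schemes isomorphic to $\mu_p^r$,
$r\ge0$. The maximum is attained at a subgroup with $\nu(H)=0$.
\end{thm}

\begin{cor}\label{cor.char0}
Suppose that $G$ is semisimple and satisfies the hypothesis of (b). Let
$G_\bbC$ be the complex group with the same root datum. Then the maximum in
(b) is at most $\ed(G_\bbC;p)$. In particular,
$\ed(G;p)\le\ed(G_\bbC;p)+1$.
\end{cor}

In Section~\ref{sect.examples} we show that $\ed(E_8;3)=22$ and
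$\ed(E_6^{\rm ad};3)=12$ in characteristic $3$, and that $\ed(\Spin_{11})=6$
and $\ed(\Spin_{12})=7$ in characteristic $2$. These two spin groups lie in
the range $11\le n\le14$ not covered by~\cite{To}. They have
$\varepsilon=1$, and they show that the last inequality of
Corollary~\ref{cor.char0} is sharp. We also show that $\nu(H)$ cannot be
omitted from (a). The same example, in characteristic zero, gives a negative
answer to Ofek's question~\cite[Question 1.4]{Of} whether
$\ed(G)\ge\ed(C_G(H))$ without an anisotropy hypothesis. Part (b) does not
cover every reductive group; see Remark~\ref{rem.open} for what is left open.

The test torsors in the proof of (a) are loop torsors, as in~\cite{GR}
and~\cite{Of}, and the numerical input is the incompressibility theorem of
Karpenko and Merkurjev~\cite{KM}. The difficulty at $p$ is that a loop torsor
may descend to a wildly ramified torsor. Baek~\cite{Ba} deals with this for
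central simple algebras by computing in Brauer groups. We take leading terms
of a flag and count differentials instead of transcendence degrees. The
upper bound in (b), whose shape was suggested by~\cite[Conjecture 4.7]{GOY},
comes from a Chern class construction and a theorem of Reichstein and
Vistoli~\cite{RV}. An extra parameter of Artin--Schreier type, such as
$\varepsilon(G)$ accounts for, already appears in~\cite{BC} and~\cite{McK}.

We keep the following notation.
\[ \begin{array}{lcl}
k && \text{algebraically closed field of characteristic $p>0$}\\
G,\ \fg && \text{connected reductive $k$-group and its Lie algebra}\\
H,\ C && \text{subgroup scheme $\mu_p^r\subset G$ and its (smooth) centralizer}\\
\tw{\alpha}{Y} && \text{twist of $Y$ by the torsor $\alpha$}\\
\rk_L(S) && \text{dimension of the span of $\{ds: s\in S\}$ in $\Omega_{L/k}$}
\end{array} \]

\section{General torsors}\label{sect.general}

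All fields contain $k$. Varieties are reduced and quasi-projective, but may
be reducible. A \emph{$p$-closure} of a field is a $p$-closed algebraic
extension whose finite subextensions have degree prime to $p$. It is a
separable extension, and need not be perfect. A subfield which is
algebraically closed in a $p$-closed field is itself $p$-closed
\cite[Lemma 2.2]{Ba}. If $S$ is a subset of a field $L$, then $\rk_L(S)$ is
the largest number of $p$-independent elements of $S$. In particular,
$\rk_L(S)\le\trdeg_k k(S)$.

Let $\Gamma$ be a smooth linear algebraic $k$-group, $Y$ a $\Gamma$-variety
and $\alpha$ a $\Gamma$-torsor over $K$. We identify the $K$-points of
$\tw{\alpha}{Y}$ with the equivariant $k$-morphisms $\alpha\to Y$, and call a
point \emph{dominant} if this morphism is dominant.

Suppose $K/k$ is finitely generated. We call $\alpha$ \emph{general} if, for
every $\Gamma$-torsor $\alpha'$ over a field $K'$, there is a $k$-embedding
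of $K$ in a rational function field $K''=K'(x_1,\dots,x_n)$ such that
$\alpha_{K''}\simeq\alpha'_{K''}$. For $\Gamma\subset\GL_n$, the generic
fibre of $\GL_n\to\GL_n/\Gamma$ is general by Hilbert's Theorem 90. This is
the usual generic torsor, and its essential $p$-dimension is
$\ed(\Gamma;p)$; see~\cite[\S3]{Me}. A general torsor remains general when
variables are adjoined to $K$.

\begin{lem}\label{lem.general}
Let $\alpha$ be general. If $\tw{\alpha}{Y}$ has a point over a $p$-closure
of $K$, then $\tw{\alpha'}{Y}$ has a rational point for every torsor
$\alpha'$ over a $p$-closed field $K'$.
\end{lem}

\begin{proof}
The point is defined over a finite extension $E/K$ of degree prime to $p$.
Some residue field of $E\otimes_KK''$ has degree prime to $p$ over $K''$.
Spreading out gives a morphism $U'\to\tw{\alpha'}{Y}$, where $U'$ is a finite
\'etale cover, of degree prime to $p$, of a dense open subset $U$ of an
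affine space over $K'$. The fibre over a point of $U(K')$ contains a
rational point.
\end{proof}

We will apply this to the varieties of nonzero nilpotent elements of $\fg$,
of subspaces of nilpotent elements, of embeddings $\mu_p^r\to G$, and of
elements of order $p$. Thus $\nu(H)$, $\varepsilon(G)$ and the hypothesis of
Theorem~\ref{thm.main}(b) can all be read off from a general torsor over a
$p$-closure.

\begin{lem}\label{lem.lie}
A nonzero finite-dimensional restricted Lie algebra over a $p$-closed field
contains an element $x\ne0$ with $x^{[p]}=0$ or $x^{[p]}=x$.
\end{lem}

\begin{proof}
If there is no nonzero nilpotent element, a high iterated $p$-th power of a
nonzero element generates a nonzero torus. Over a separable closure the
solutions of $x^{[p]}=x$ in this torus form a nonzero finite
$\mathbb F_p$-space. The Galois group is a pro-$p$ group, so it fixes a
nonzero vector.
\end{proof}

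\section{Lifts through a central subgroup}\label{sect.lifts}

Fix a general $C/H$-torsor $P$ over a field $K$. A \emph{lift} of $P$ over an
extension $E/K$ is a $C$-torsor $\beta$ together with an isomorphism
$\beta/H\simeq P_E$. The obstruction to lifting is a homomorphism
$\chi\mapsto a_\chi$ from $H^*$ to the Brauer group. When it vanishes, the
group $H^1(E,H)=(E^\times/E^{\times p})^r$ acts simply transitively on the
isomorphism classes of lifts. We write this action as $b\cdot\beta$.

Choose a basis $\chi_1,\dots,\chi_r$ realizing $R(H)$. Let $X$ be the product
of the Severi--Brauer varieties of the division algebras representing the
classes $a_{\chi_i}$. We use two results of Karpenko and Merkurjev, both valid
in characteristic $p$.

\smallskip
(1) The index of $a_\chi$ is $d(\chi)$; see \cite[Theorem 4.4 and
Remark 4.5]{KM} or \cite[Theorem 6.1]{Me}. Hence $\dim X=R(H)-r$.

\smallskip
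(2) No proper closed subvariety of $X$ has a point over an extension of
$K(X)$ of degree prime to $p$; see \cite[Theorem 2.1]{KM}.

\smallskip
Put $F=K(X)$. The next lemma is a standard consequence of (2).

\begin{lem}\label{lem.degree}
Let $F'/F$ be a finite extension of degree prime to $p$ and $x\in X(F')$.
Then $x$ lies over the generic point of $X$, and the resulting embedding
$F\to F'$ has degree prime to $p$.
\end{lem}

\begin{proof}
Write $\overline{\Ch}$ for the image of the mod $p$ Chow group in the mod $p$
Chow group over an algebraic closure of $K$. Over $F$ the variety $X$ is a
product of projective spaces. So a subvariety with nonzero class in
$\overline{\Ch}(X)$ acquires a zero-cycle of degree prime to $p$ over $F$. By
(2), $\overline{\Ch}{}^j(X)=0$ for $j>0$.

The projection $X\times X\to X$ is a product of projective bundles. It
follows that $\overline{\Ch}_{\dim X}(X\times X)$ is one-dimensional, spanned
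by the diagonal. Therefore the degrees over the two factors of any cycle of
dimension $\dim X$ are congruent modulo $p$. Apply this to the cycle defined
by the inclusion $F\subset F'$ and the point $x$.
\end{proof}

Choose a lift $\beta$ over $F$ and variables $t=(t_1,\dots,t_r)$. We will
study the lift
\[ \gamma=t\cdot\beta\quad\text{over}\quad F(t). \]
It is a general $C$-torsor. Indeed, given a $C$-torsor $\beta'$ over $K'$,
embed $K$ in a rational extension $K_1$ of $K'$ over which
$P\simeq\beta'/H$. Then $K_1(X)$ is rational over $K_1$ and contains $F$, and
over this field $\beta=b\cdot\beta'$ for some $b$. Now send $t_i$ to
$y_i^p/b_i$, where the $y_i$ are new variables.

\begin{lem}\label{lem.lift}
Let $E/F(t)$ be a finite extension of degree prime to $p$. If the lift
$\gamma_E$ descends to a lift over a field $E_0$ with $K\subset E_0\subset E$,
then $\Omega_{E/E_0}=0$.
\end{lem}

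\begin{proof}
Extend the $(t_1,\dots,t_r)$-adic valuation to $E$ in such a way that the
ramification index and the residue degree are prime to $p$. Let $\cO$ be the
valuation ring and $F'$ the residue field. Since $P$ lifts over $E_0$, there
is a point $x\in X(E_0)$. Apply Lemma~\ref{lem.degree} to its reduction. We
find that $x$ is an embedding of $F$ in $E_0\cap\cO$, and that $F'$ is finite
and separable over the reduction of $x(F)$.

We have $\gamma_E=b\cdot x^*\beta$ with $b_i\in E_0^\times$. The lifts $\beta$
and $x^*\beta$ are both defined over $\cO$, so they differ by units. Hence
$b_i$ and $t_i$ have the same value modulo $p$. The $b_i$, together with a
$p$-basis of $x(F)$, are therefore $p$-independent in $E$. They lie in $E_0$,
and their number is $\trdeg_kE$.
\end{proof}

\begin{prop}\label{prop.rank}
Let $E$ be as in Lemma~\ref{lem.lift}. Let $V_1,\dots,V_n$ be representations
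of $C$ on which $H$ acts by characters generating $H^*$, and put
$V^\circ=\prod_j(V_j\setminus0)$. Then the differential of any equivariant
$k$-morphism $v\colon\gamma_E\to V^\circ$ has rank at least $R(H)$ at the
generic points of $\gamma_E$.
\end{prop}

\begin{proof}
The group $H$ acts freely on $V^\circ$. So $P\times V^\circ$ is a $C$-torsor
over the $K$-variety $Q=\tw{P}{(V^\circ/H)}$, and it is a lift of $P$. The
morphism $v$ gives a point $q\in Q(E)$ along which this lift pulls back to
$\gamma_E$. Lemma~\ref{lem.lift}, applied to the residue field of $q$, shows
that $\Spec E\to Q$ is formally unramified. Hence so is
$\gamma_E\to P\times V^\circ$. In other words, the differentials of the
coordinates of $v$ generate $\Omega_{\gamma_E/P}$. At a generic point this
space has dimension at least $\trdeg_KE=\dim X+r=R(H)$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}(a)}\label{sect.a}

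We first describe leading terms. Let $\beta$ be a $C$-torsor over any field
$F$, and let $\gamma=t\cdot\beta$. Let $\widehat E$ be a finite extension of
$F((t_1))\dots((t_r))$ of degree prime to $p$. It is tamely ramified, so
\[ \widehat E=F'((t_1'))\dots((t_r')), \]
where each $t_i$ is a monomial in the $t_j'$ with coefficient in $F'$. Both
$F'/F$ and $E_1/F(t)$ have degree prime to $p$, where $E_1=F'(t')$.

Put $s_i=t_i^{1/p}$. The torsor $\gamma$ is the twist of $\beta$ by the
$H$-torsor $\widehat E(s)/\widehat E$. This operation takes an $F$-linear
representation $M=\bigoplus M_\chi$ of $H$ to
\begin{equation}\label{e.graded}
\bigoplus_{\chi\in H^*}M_\chi\otimes_F s^\chi\widehat E ,
\end{equation}
where $s^\chi$ is a monomial in the $s_i$ of weight $-\chi$. The monomials
$s^\chi t'^{\,m}$ have distinct values. So a nonzero element of
\eqref{e.graded} has a \emph{leading term} $y\otimes s^\chi t'^{\,m}$, with
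$0\ne y\in M_\chi\otimes_FF'$. The leading term belongs to the twist of $M$
over $E_1$.

Now return to the torsors $\beta$ and $\gamma$ of Section~\ref{sect.lifts}.
Part (a) is a consequence of the following stronger statement.

\begin{prop}\label{prop.lower}
Let $\alpha$ be a general $G$-torsor, extended to a $p$-closure $K'$ of its
base field. If $\alpha$ descends to a subfield $K_0\subset K'$, then
\[ \rk_{K'}(K_0)\ge\delta(H)-\nu(H). \]
\end{prop}

\begin{proof}
Put $d=\rk_{K'}(K_0)$. We may assume that $K_0$ is finitely generated, and
that the descent takes place within a finite subextension of $K'$. After
adjoining variables to the field $K$ of Section~\ref{sect.lifts}, we may
embed the base field of $\alpha$ in $F(t)$ so that $\alpha$ becomes the
$G$-torsor $\gamma_G$ induced by $\gamma$. We obtain a field $\widehat E$ as
above and an embedding $K_0\subset\widehat E$ such that $\gamma_G$ descends
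from $\widehat E$ to a torsor $\alpha_0$ over $K_0$, and
$\rk_{\widehat E}(K_0)\le d$.

Choose a faithful representation $G\subset\GL(V)$ of dimension $n$. Let
$Y\subset\prod_{j=1}^n(\Lambda^jV\setminus0)$ be the variety of tuples
\[ (e_1,\ e_1\wedge e_2,\ \dots,\ e_1\wedge\dots\wedge e_n), \]
where $e_1,\dots,e_n$ is a basis of $V$. It is cut out by multihomogeneous
equations, and the scheme-theoretic stabilizers of its points are unipotent.
A basis of $\tw{\alpha_0}{V}$ gives a $K_0$-point
$v=(\omega_1,\dots,\omega_n)$ of $\tw{\alpha_0}{Y}$. Let $L$ be the function
field of $\gamma_G$ over $\widehat E$. The coordinates of $v$ lie in the
function field of $\alpha_0$, so at most $d+\dim G$ of them are
$p$-independent in $L$.

Apply \eqref{e.graded} to $M=\tw{\beta}{\Lambda^jV}$. The leading term of
$\omega_j$ is the product of a monomial and a nonzero vector $y_j$ of some
weight $\psi_j\in H^*$. These leading terms form an $E_1$-point $\bar v$ of
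$\tw{\gamma}{Y}$.

Formula \eqref{e.graded} also describes the coordinate ring of $\gamma_G$.
Leading terms in this ring are multiplicative, because $G$ is connected.
Each nonzero coordinate of $\bar v$ is the leading term of the corresponding
coordinate of $v$. A relation $\sum c_I^pg^I=0$ among functions $g_i$ gives,
on taking lowest terms, a relation of the same kind among their leading
terms. Therefore
\begin{equation}\label{e.upper}
\rank(d\bar v)\le d+\dim G ,
\end{equation}
where $\bar v$ is viewed as a morphism $(\gamma_G)_{E_1}\to Y$.

We now bound this rank from below, at a generic point $x$ of
$\gamma_{E_1}\subset(\gamma_G)_{E_1}$. The morphism $\bar v$ sends
$\gamma_{E_1}$ into the product of the weight spaces
$V_j=(\Lambda^jV)_{\psi_j}$. The common kernel of the $\psi_j$ is
diagonalizable and fixes a point of $Y$, so it is trivial. By
Proposition~\ref{prop.rank}, the directions tangent to $\gamma_{E_1}$
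contribute a subspace of $\bigoplus_jV_j$ of dimension at least $R(H)$.

For $\chi\ne0$ the directions in $\fg_\chi$ contribute the subspace
\[ \fg_\chi\cdot\bar v(x)\ \subset\ \bigoplus_j(\Lambda^jV)_{\psi_j+\chi}. \]
The spaces on the right, as $\chi$ ranges over $H^*$, are independent. The
kernel of $\xi\mapsto\xi\cdot\bar v(x)$ on $\fg_\chi$ is obtained by scalar
extension from the annihilator of $(y_1,\dots,y_n)$ in
$\tw{\beta}{\fg}_\chi\otimes_FF'$. This annihilator consists of nilpotent
elements.

The group $H$ acts trivially on the Grassmannians of $\fg_\chi$, so their
twists by $\beta$ and by $\gamma$ agree. As $\gamma$ is general,
Lemma~\ref{lem.general} shows that the dimensions of these annihilators add
up to at most $\nu(H)$. Thus
\[ \rank(d\bar v)\ge R(H)+\dim G-\dim C-\nu(H). \]
Comparing with \eqref{e.upper} gives $d\ge\delta(H)-\nu(H)$.
\end{proof}

\section{Generic stabilizers}\label{sect.generic}

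Let a smooth linear group $\Gamma$ act on a variety $Z$, permuting its
components transitively. On a dense invariant open subset the quotient stack
is a gerbe over an algebraic space \cite[Tag 06RC]{St}. Its generic fibre
$\cG$ is a gerbe over the field $k(Z)^\Gamma$, which we call the
\emph{generic gerbe} of $Z$. The points of $\cG$ are the pairs consisting of
a torsor $\alpha$ and a dominant point of $\tw{\alpha}{Z}$.

The absolute Galois group of a $p$-closed field of characteristic $p$ is a
free pro-$p$ group \cite[II.2.2]{Se}. Hence every finite \'etale gerbe over
such a field has a rational point.

\begin{lem}\label{lem.generic}
Let $\widetilde Z\to Z$ be a $\Gamma$-equivariant $\bbG_m^r$-torsor. Assume
that the generic stabilizer of $\Gamma$ on $\widetilde Z$ is \'etale.

\smallskip
(a) The field $k(\widetilde Z)^\Gamma$ is generated by eigenvectors of
$\bbG_m^r$.

\smallskip
(b) The gerbe $\cG$ has a point over a finite extension $\Omega$ of
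$k(Z)^\Gamma$ of degree prime to $p$. Let $S$ be its stabilizer, and let
$\lambda=(\lambda_i)\colon S\to\bbG_m^r$ describe the action on the fibre of
$\widetilde Z$. We may choose $\Omega$ so that $S^0$ is split diagonalizable
and $S$ has an open subgroup $S^0Q$ of index prime to $p$, where $Q$ is an
\'etale $p$-group commuting with $S^0$.

\smallskip
(c) For any character $\psi$ of an open subgroup of $S$, some multiple
$m\psi$ with $m$ prime to $p$ is an integral combination of the $\lambda_i$.
\end{lem}

\begin{proof}
Let $M\subset\bbG_m^r$ be the image of the geometric generic stabilizer.
Inertia acts trivially on the $\bbG_m^r/M$-torsor over $\cG$ induced by
$\widetilde Z$. So this torsor descends to $k(Z)^\Gamma$, where it is trivial
by Hilbert's Theorem 90. Its function field is $k(\widetilde Z)^\Gamma$,
which proves (a). The part of $[\widetilde Z/\Gamma]$ lying over a rational
point of this torsor is a finite \'etale gerbe over $k(Z)^\Gamma$ which maps
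to $\cG$. Hence $\cG$ has a point over a $p$-closure. We work over this
field, and descend to a finite extension $\Omega$ at the end.

The group $S_1=\ker\lambda$ is \'etale. The commutator map
$S^0\times S^0\to S_1$ is therefore trivial, and $S^0$ centralizes $S_1$.
Over an algebraic closure, the unipotent factor of $S^0$ is connected and
lies in $S_1$, so $S^0$ is of multiplicative type. The $\lambda_i$ generate a
subgroup of its character group whose index is $|S^0\cap S_1|$, and this is
prime to $p$. The character group has no torsion prime to $p$, so the Galois
action on it is trivial. Characters of \'etale groups have order prime to
$p$, and (c) follows.

The number of Sylow $p$-subgroups of $S_1$ is prime to $p$, so one of them,
$Q$, is Galois stable. Since $S/S^0S_1\simeq\pi_0(M)$ has order prime to $p$,
so has the index of $S^0Q$ in $S$.
\end{proof}

\section{A model of dimension $R(H)$}\label{sect.model}

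Let $\chi_1,\dots,\chi_r$ be a basis realizing $R(H)$ and put
$n_i=d(\chi_i)$. Choose representations $V_i,W_i$ of $C$ on which $H$ acts by
$\chi_i$, with $\dim V_i-\dim W_i=n_i$. Let $Z$ be a $C$-variety with an
equivariant morphism to $\prod_i\bbP(V_i)$. We write $\widetilde Z\to Z$ for
the pullback of the $\bbG_m^r$-torsor $\prod_i(V_i\setminus0)$, and $\cL_i$
for the pullback of $\cO(1)$ from $\bbP(V_i)$. Put
$h=\prod_ic_1(\cL_i)^{n_i-1}$.

\begin{prop}\label{prop.model}
Let $\beta$ be a $C$-torsor over a $p$-closed field. Suppose that every
$x\in\tw{\beta}{\Lie(C)}$ with $x^{[p]}=0$ or $x^{[p]}=x$ lies in $\Lie(H)$.
Then there is a projective $C$-variety $Z$ over $\prod_i\bbP(V_i)$, whose
components are permuted transitively, such that $\dim\widetilde Z=R(H)$ and
every twist of $\widetilde Z$ over a $p$-closed field has a rational point.
\end{prop}

\begin{proof}
Consider pairs $(Z,\cE)$ of the following kind. The variety $Z$ is a
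projective $C$-variety over $\prod_i\bbP(V_i)$, with a linearized ample
bundle, whose components are permuted transitively. The bundle $\cE$ is a
linearized vector bundle of rank $e=\dim Z-(R(H)-r)$. The group $H$ acts
trivially on $Z$ and on $\cE$, and
\[ \deg\bigl(c_e(\cE)\,h\cap[Z]\bigr)\not\equiv0\pmod p . \]
One such pair is $Z=\prod_i\bbP(V_i)$, $\cE=\bigoplus_iW_i\otimes\cL_i$; the
degree is then $1$.

The bundles $\cE$ and $\cL_i$ descend to every twist of $Z$, which therefore
has a zero-cycle of degree prime to $p$. Over a $p$-closed field this yields
a rational point, and the point lifts to $\widetilde Z$. It remains to show
that if $e>0$, there is a pair with $e$ replaced by $e-1$.

Take a rational point of $\tw{\beta}{\widetilde Z}$. The Lie algebra of its
stabilizer meets $\Lie(H)$ trivially, so it is zero by Lemma~\ref{lem.lie}.
By semicontinuity the generic stabilizer on $\widetilde Z$ is \'etale, and
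Lemma~\ref{lem.generic} applies. It provides a $C$-torsor $\beta_0$ over
$\Omega$ and a dominant point $z$ of $\tw{\beta_0}{Z}$ with stabilizer $S$.
The $Q$-invariants in the fibre $\cE_z$ are nonzero, and they contain an
eigenline $\ell$ for $S^0$.

Let $Z_1$ be the closure of the image of
$(z,\ell)\colon\beta_0\to\bbP(\cE)$. The morphism $\beta_0/S^0Q\to Z$ is
generically finite, of degree $[S:S^0Q]\,[\Omega:k(Z)^C]$, and it factors
through $Z_1$. Hence $Z_1\to Z$ is generically finite of degree prime to $p$.

Let $\cL\subset\cE|_{Z_1}$ be the tautological line bundle. By
Lemma~\ref{lem.generic}(c), there are integers $m$ and $c_i$, with $m$ prime
to $p$, such that the generic stabilizer acts trivially on the fibre of
$\cL^m\otimes\bigotimes_i\cL_i^{c_i}$. Restricting to $H$, we see that $p$
divides every $c_i$. This line bundle has a nonzero invariant rational
section. Its divisor $\Delta$ is $C$-invariant and represents
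$m\,c_1(\cL)\cap[Z_1]$ modulo $p$. As
$c_e(\cE)=c_1(\cL)c_{e-1}(\cE/\cL)$ on $Z_1$, we obtain
\[ \deg\bigl(c_{e-1}(\cE/\cL)\,h\cap\Delta\bigr)\not\equiv0\pmod p . \]
Write $\Delta$ as a combination of $C$-orbits of prime divisors. One of these
orbits, with the restriction of $\cE/\cL$, is the required pair.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}(b)}\label{sect.b}

Let $\alpha$ be the generic $G$-torsor, extended to a $p$-closure $K$ of its
base field. By Lemma~\ref{lem.general} it is strongly anisotropic. Choose an
embedding $\mu_p^r\to\tw{\alpha}{G}$ with $r$ as large as possible.

Homomorphisms $\mu_p^r\to G$ correspond to commuting $r$-tuples of elements
of $\fg$ with $x^{[p]}=x$. They form a smooth closed subscheme of $\fg^r$,
which is a disjoint union of open orbits \cite[Expos\'es IX and XI]{SGA3}.
Our embedding thus gives a reduction of $\alpha$ to $C=C_G(H)$, for some
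$H\simeq\mu_p^r\subset G$, and $G/C$ is a closed subvariety of $\fg^r$. We
have $\nu(H)=0$. Put $\delta=\delta(H)$.

By Lemma~\ref{lem.general}, strong anisotropy and the maximal value of $r$
are the same for all general torsors over $p$-closures. So every reduction of
such a torsor to $C$ satisfies the hypothesis of
Proposition~\ref{prop.model}. Let $Z$ be given by that proposition, and set
\[ \cZ=G\times^CZ,\qquad\widetilde\cZ=G\times^C\widetilde Z,\qquad
   \kappa=k(\widetilde\cZ)^G . \]
The variety $\widetilde\cZ$ is irreducible of dimension $\delta+\dim G$. Each
of its twists over a $p$-closed field has a rational point.

\begin{lem}\label{lem.rigid}
Let $\alpha'$ be a general $G$-torsor, extended to a $p$-closure $K'$. Every
$K'$-point $v$ of $\tw{\alpha'}{\widetilde\cZ}$ is dominant and has \'etale
stabilizer. Moreover $\trdeg_k\kappa=\delta$, the extension $K'/\kappa$
defined by $v$ is separable, and $\alpha'$ descends to $\kappa K'^p$.
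\end{lem}

\begin{proof}
The point $v$ determines a reduction of $\alpha'$ to $C$. Its stabilizer is
\'etale by Lemma~\ref{lem.lie}, as in the previous proof. Let $\cZ'$ be the
closure of the image of $v$, and put $\kappa'=k(\cZ')^G\subset K'$. The
generic gerbe of $\cZ'$ is finite and \'etale, so
$\trdeg_k\kappa'=\dim\cZ'-\dim G\le\delta$.

Points of an \'etale gerbe descend along purely inseparable extensions. Hence
$\alpha'$ descends to $\kappa'K'^p$, and Proposition~\ref{prop.lower} gives
$\rk_{K'}(\kappa')\ge\delta$. Thus $\cZ'=\widetilde\cZ$, and $\kappa$ has a
transcendence basis which is $p$-independent in $K'$.
\end{proof}

Since $\alpha$ descends to $\kappa K^p$, Proposition~\ref{prop.lower} shows
that $\delta(H')-\nu(H')\le\delta$ for every $H'$. So the maximum in (b)
equals $\delta$, and $\ed(G;p)\ge\delta$ by (a).

Next we prove that $\ed(G;p)\le\delta+\varepsilon(G)$. Choose a $K$-point of
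$\tw{\alpha}{\widetilde\cZ}$, and let $\kappa_1$ be the algebraic closure of
$\kappa$ in $K$. It is $p$-closed, so over $\kappa_1$ the generic gerbe of
$\widetilde\cZ$ is the classifying stack of a finite \'etale group $S$. By
\cite{RV}, the essential $p$-dimension of $S$ over $\kappa_1$ is $1$ if $p$
divides $|S|$, and $0$ otherwise. In the first case the stabilizer of our
point has a nontrivial Galois stable Sylow $p$-subgroup. The pro-$p$ Galois
group of $K$ fixes an element of order $p$ in its centre, and so
$\varepsilon(G)=1$. In both cases $\ed(\alpha)\le\delta+\varepsilon(G)$.

The following proposition completes the proof.

\begin{prop}\label{prop.wild}
If $\tw{\alpha}{G}(K)$ contains an element $u$ of order $p$, then
$\ed(G;p)>\delta$.
\end{prop}

\begin{proof}
Let $a$ be a variable. Twist $\alpha$ over $K((1/a))$ by the Artin--Schreier
extension $y^p-y=a$, sending a generator $\sigma$ of its Galois group to $u$.
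Call the result $\alpha^u$, and assume that $\ed(G;p)\le\delta$.

Over a $p$-closure, $\alpha^u$ descends to a subfield of transcendence degree
at most $\delta$. We may take this subfield to be $p$-closed, and then the
corresponding twist of $\widetilde\cZ$ has a point. Passing to a finite
level, we obtain
\begin{itemize}
\item a finite extension $E/K((1/a))$ of degree prime to $p$;
\item a finitely generated subfield $K_0\subset E$ with
$\trdeg_kK_0\le\delta$, and a descent $\alpha_0$ of $\alpha^u_E$ to $K_0$;
\item a $K_0$-point $v$ of $\tw{\alpha_0}{\widetilde\cZ}$, with image $z$ in
$\tw{\alpha_0}{\cZ}$.
\end{itemize}
The field $E'=E(y)$ is totally and wildly ramified over $E$. It has the form
$K((\pi))$, and $\alpha^u_{E'}=\alpha_{E'}$.

We claim that $z\in\tw{\alpha}{\cZ}(K[[\pi]])$. If an element
$x\in\tw{\alpha}{\fg}\otimes K((\pi))$ with $x^{[p]}=x$ had a pole, its
leading coefficient would be nilpotent. So every $K((\pi))$-point of
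$\tw{\alpha}{(G/C)}$ is integral. The claim follows because $\cZ\to G/C$ is
proper.

Write $v=v_0\cdot\pi^m$, where $v_0$ is integral and $\pi^m\in\bbG_m^r(E')$
is a tuple of powers of $\pi$. Let $\bar v_0$ be the reduction of $v_0$. Then
$\bar v=\bar v_0\cdot\pi^m$ is a $K(\pi)$-point of
$\tw{\alpha}{\widetilde\cZ}$. By Lemma~\ref{lem.rigid} it is dominant, and
$K(\pi)$ is separable over $\bar v^*\kappa$. In particular, the reduction of
$z$ is dominant.

Let $\varphi\in\kappa$ be an eigenvector of $\bbG_m^r$. It is invertible over
the generic point of $\cZ$, so $\varphi(v)\in K_0$ is defined and has leading
term $\varphi(\bar v)$. Let $\overline K_0\subset K(\pi)$ be the field
generated by the leading terms of the elements of $K_0$. It contains
$\bar v^*\kappa$ by Lemma~\ref{lem.generic}(a), and its transcendence degree
is at most $\delta$. It is therefore algebraic over $\bar v^*\kappa$, and
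\begin{equation}\label{e.separable}
K(\pi)\ \text{is separable over}\ \overline K_0 .
\end{equation}

Apply Lemma~\ref{lem.generic}(b) to $\cZ$. The classifying stack of $S^0$
over $\Omega$ is a finite \'etale cover of the generic gerbe. It spreads out
to an equivariant finite \'etale cover $\cZ_1$ of a dense open subset of
$\cZ$. Over the generic point of $\cZ$, the stabilizers on $\cZ_1$ are of
multiplicative type, so they contain no element of order $p$.

The fibre of $\tw{\alpha_0}{\cZ_1}$ over $z$ is a finite \'etale
$K_0$-scheme. It is unramified over $E'$, because $z$ is integral with
dominant reduction. Hence it has a point $z_1$ over $K_1((\pi))$, for some
finite separable extension $K_1/K$. Let $L\subset K_1((\pi))$ be the residue
field of $z_1$; it is finite and separable over $K_0$. By
\eqref{e.separable}, the subfield of $K_1(\pi)$ generated by the leading
terms of $L$ is separable over $\overline K_0$. This means that $L/K_0$ has
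separable residue extension and ramification index prime to $p$. So $EL/E$ is
tamely ramified.

It follows that $\sigma$ extends to an automorphism of $E'L$ over $EL$ which
acts trivially on the residue field. Regard $z_1$ as an $E'L$-point of
$\tw{\alpha}{\cZ_1}$. It is integral, and $\sigma(z_1)=u^{\pm1}z_1$ because
it is an $EL$-point of the twist by $\alpha^u$. Its reduction is then fixed
by $u$ and lies over the generic point of $\cZ$. This is a contradiction.
\end{proof}

\section{Computing the invariants}\label{sect.criteria}

\begin{proof}[Proof of Corollary~\ref{cor.char0}]
Let $H$ be the subgroup of Section~\ref{sect.b}, and let $\beta$ be a
reduction of $\alpha$ to $C$. Being central in the reductive group $C^0$, the
group $H$ lies in a maximal torus. So it lifts to a subgroup of the Chevalley
group scheme over the Witt vectors $W(k)$, with smooth centralizer
$\mathcal C$. Let $k_0$ be an algebraic closure of the fraction field of
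$W(k)$. Any representation of $\mathcal C_{k_0}$ has a stable lattice over a
finite extension of $W(k)$, and can be reduced to characteristic $p$. Hence
$d(\chi)$ divides its analogue over $k_0$, and
$\delta(H)\le\delta(H_{k_0})$.

By smoothness, $\beta$ lifts to a Cohen ring of $K$. Adjoin $k_0$ to the
fraction field of this ring and pass to a $p$-closure. The result is a valued
field with residue field $K$. A proper parabolic subgroup of the twisted form
of $G$ over this field would specialize to one of $\tw{\alpha}{G}$,
contradicting strong anisotropy. Thus $\mathcal C_{k_0}$ has an anisotropic
torsor over a $p$-closed field, and \eqref{e.tame} gives
$\delta(H_{k_0})\le\ed(G_{k_0};p)=\ed(G_\bbC;p)$.
\end{proof}

Let $T\subset G$ be a maximal torus, with character group $\Lambda$ and Weyl
group $W$. Suppose $H\subset T$, and let $W_H$ be the subgroup of $W$ acting
trivially on $H$. The weight multiplicities of a representation of $C$ are
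invariant under $W_H$. So if a $p$-subgroup of $W_H$ has only orbits of size
at least $p^n$ on the weights restricting to $\chi$, then $d(\chi)\ge p^n$.

Now assume that $p=2$, or that $p=3$ and $G$ is simply laced. Let $w\in W$ be
an element of order $p$ which fixes no nonzero weight. Then $H_w=T^w$ is
isomorphic to $\mu_p^r$, with $r=\dim T/(p-1)$ and character group
$\Lambda/(1-w)\Lambda$. A $w$-orbit $O$ of roots has the form
$\{\theta,-\theta\}$ or $\{\theta,\theta',-\theta-\theta'\}$, and it
determines a homomorphism $\SL_p\to G$. Let $h_O\in\Lie(T)$ be the image of
the identity matrix. It is the class of $\theta^\vee$ if $p=2$, and of
$\theta^\vee-\theta'^{\,\vee}$ if $p=3$.

\begin{lem}\label{lem.roots}
Suppose that no root is trivial on $H_w$. For each character of $H_w$,
suppose that the root spaces belonging to distinct orbits $O$ with this
restriction commute, and that the corresponding $h_O$ are linearly
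independent. Then $C_G(H_w)$ has a strongly anisotropic torsor over a
$p$-closed field. Consequently, the same is true of $G$ and of $C_G(H)$ for
every $H\subset H_w$, and $\nu(H)=0$.
\end{lem}

\begin{proof}
Let $\beta$ be a torsor under the extension of $\langle w\rangle$ by $T$,
over a $p$-closed field, whose $\langle w\rangle$-quotient is nontrivial. The
generic torsor provides one. The degree zero part of $\tw{\beta}{\fg}$ is the
Lie algebra of a torus.

Let $0\ne x\in\tw{\beta}{\fg}_\chi$ with $\chi\ne0$. Over a separable closure
$x$ is a sum of root vectors, and its support is stable under $w$. So
$x=\sum x_O$, where each $x_O$ comes from a cyclic monomial matrix in
$\Lie(\SL_p)$. Then $x^{[p]}=\sum c_Oh_O$ with all $c_O\ne0$. This is a
nonzero element of $\Lie(T)$, so $x$ is not nilpotent.

The leading term of a nilpotent element is nilpotent and homogeneous. Hence
$t\cdot\beta$ is strongly anisotropic over a $p$-closure of the iterated
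Laurent series field.
\end{proof}

\begin{lem}\label{lem.epsilon}
Let $G$ be semisimple, and suppose that $C=C_G(H)$ has a strongly anisotropic
torsor over a $p$-closed field. Let $V=\bigoplus_iV_i$ be a representation of
$C$ of dimension $R(H)$, where $H$ acts on the $V_i\ne0$ by a basis of $H^*$.
If a general vector of $V$ is fixed by no element of $C$ of order $p$, then
$\varepsilon(G)=0$.
\end{lem}

\begin{proof}
Suppose $\varepsilon(G)=1$. Let $\beta$ be a general $C$-torsor, extended to
a $p$-closure $F$. It is strongly anisotropic. The twist of $G$ by
$t\cdot\beta$ has a point $u$ of order $p$ over some field $\widehat E$ as in
Section~\ref{sect.a}. Thus $u$ is an $H$-equivariant point of $\tw{\beta}{G}$
over $\widehat E(s)$, which is again an iterated Laurent series field over
$F$.

We claim that $u$ is integral and that its reduction has order $p$. Strong
anisotropy passes to Laurent series fields, so it is enough to treat one
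variable $\pi$. The lattice $\tw{\beta}{\fg}[[\pi]]$ consists exactly of the
elements whose iterated $p$-th powers are bounded. It is therefore preserved
by $u$. Since the adjoint representation is a finite morphism, $u$ is
integral. If its reduction were trivial, the leading coefficient of $u-1$ in
a faithful representation would be a nonzero nilpotent element of
$\tw{\beta}{\fg}$. This proves the claim.

The reduction of $u$ is fixed by $H$, so it lies in $\tw{\beta}{C}(F)$. By
Lemma~\ref{lem.general}, the twist of $C$ by the torsor $\gamma$ of
Section~\ref{sect.lifts} also has a point of order $p$ over a $p$-closure.
This point fixes a nonzero vector in each $\tw{\gamma}{V_i}$. By
Proposition~\ref{prop.rank} the resulting point of $\tw{\gamma}{V}$ is
dominant, contrary to our assumption.
\end{proof}

\section{Examples}\label{sect.examples}

In characteristic zero,
\[ \ed(\Spin_{11})=5,\quad\ed(\Spin_{12})=6,\quad\ed(E_8;3)=22,\quad
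   \ed(E_6^{\rm ad};3)=12 ; \]
see \cite[\S23]{Ga} and \cite[Theorem 1.1]{GOY}.

\begin{example}\label{ex.spin}
If $\Char(k)=2$, then
\[ \ed(\Spin_{11})=\ed(\Spin_{11};2)=6,\qquad
   \ed(\Spin_{12})=\ed(\Spin_{12};2)=7. \]
\end{example}

\begin{proof}
Let $G$ be one of these groups, let $n\in\{5,6\}$ be its rank, and take
$w=-1$. In the usual coordinates, $2\Lambda$ consists of the integer vectors
whose coordinates all have the same parity. As $n\ge5$, no root lies in
$2\Lambda$, and two roots are congruent modulo $2\Lambda$ exactly when they
have the same support. The cocharacters are the integer vectors with even
sum. In this lattice $2e_i$ is nonzero modulo $2$, and $e_i+e_j$, $e_i-e_j$
are independent modulo $2$. Moreover $2e_i$ is not a root. So
Lemma~\ref{lem.roots} applies. We have $d(\chi)\ge2$ for $\chi\ne0$, whence
$\delta(H_w)\ge2n-n=n$.

We will show that every $G$-torsor reduces to a subgroup
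$\mu_2^n\times\bbZ/2\bbZ$. This gives $\ed(G)\le n+1$ and
$\varepsilon(G)=1$, and Theorem~\ref{thm.main}(b) then gives
$\ed(G;2)\ge n+1$.

Let $G=\Spin_{12}$, and let $V$ be the half-spin representation with weights
$\pm\lambda$, where $\lambda=(\frac12,\dots,\frac12)$. Let $L$ be the Levi
subgroup with roots $e_i-e_j$, and let $M$ be generated by $L$ and a lift of
$w$. The plane $\Pi=V_\lambda\oplus V_{-\lambda}$ is stable under $M$. The map
$G\times^M\Pi\to V$ is \'etale at $v=v_\lambda+v_{-\lambda}$, because the $30$
root vectors outside $L$ carry $v$ to the $30$ remaining weight lines. The
line $kv$ therefore has an open orbit in $\bbP(V)$, and its stabilizer has
dimension $35$. The reduced identity component of this stabilizer is the
derived group $\SL_6$ of $L$, whose normalizer is $M$. Any line in $\Pi$
conjugate to $kv$ is conjugate to it under $T$. It follows that
$G\times^M\Pi\to V$ is birational. We obtain an equivariant rational map
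$V\dashrightarrow G/M$, so every $G$-torsor reduces to $M$.

The image of $M$ in $\SO_{12}$ is $\GL_6\rtimes\bbZ/2\bbZ$. Hence the
quadratic form $q$ of a $G$-torsor comes from a hermitian form over a
quadratic \'etale algebra. Diagonalizing, we get
$q=\langle b_1,\dots,b_6\rangle\otimes[1,a]$. The Clifford invariant
$[a,b_1\cdots b_6)$ is trivial, so after multiplying $b_6$ by a norm we may
assume that $b_1\cdots b_6=1$. The torsor thus reduces to the preimage of
$\mu_2^5\times\bbZ/2\bbZ\subset\SO_{12}$, where $\mu_2^5$ is the kernel of
the product map on $\mu_2^6$. This preimage is
$H_w\times\bbZ/2\bbZ\simeq\mu_2^6\times\bbZ/2\bbZ$.

A $\Spin_{11}$-torsor gives a $\Spin_{12}$-torsor together with a vector of
norm $1$. Begin the diagonalization with this vector, so that $b_1=1$. The
same argument gives a reduction to $\mu_2^5\times\bbZ/2\bbZ$. The reductions
used here are analogues of those in \cite{Ga} in characteristic not $2$.
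\end{proof}

\begin{example}\label{ex.E8}
If $\Char(k)=3$, then $\ed(E_8;3)=22$.
\end{example}

\begin{proof}
Let $w$ be the product of Coxeter elements $w_1,\dots,w_4$ of the factors of
a subsystem $4A_2$. The map $1-w$ multiplies norms by $3$, so the norms in
$(1-w)\Lambda$ are divisible by $6$. Thus no root lies in $(1-w)\Lambda$, and
distinct congruent roots have inner product $-1$. Each class therefore
contains at most one orbit $O$. The vector $\theta-\theta'$ has norm $6$, so
it is not in $3\Lambda$, and $h_O\ne0$. Hence Lemma~\ref{lem.roots} applies.

Let $H\simeq\mu_3^2$ be the centre of the subgroup of type $4A_2$. Then
$H\subset H_w$, and $H^*\subset(\bbZ/3\bbZ)^4$ is the tetracode. Its nonzero
words have exactly three nonzero entries, and every such support occurs. An
element of $W_H$ fixes all words, so it lies in $W(A_2)^4$. Thus $C$ is a
central quotient of $\SL_3^4$, of dimension $32$. The orbits of
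$\langle w_1,\dots,w_4\rangle$ give $d(\chi)\ge27$ for $\chi\ne0$. So
$\delta(H)\ge54-32=22$. By Corollary~\ref{cor.char0}, the maximum in
Theorem~\ref{thm.main}(b) is $22$, and $R(H)=54$.

Let $V_1,V_2$ be the $27$-dimensional tensor product representations attached
to words with supports $\{1,2,3\}$ and $\{2,3,4\}$. Let $u=(u_1,\dots,u_4)$ be
a nontrivial unipotent element of $C$, and let $\rho_i$ be the rank of
$u_i-1$. Put
\[ \rho=\max(\rho_1,\rho_2,\rho_3)+\max(\rho_2,\rho_3,\rho_4). \]
The fixed space of $u$ in $V_1\oplus V_2$ has codimension at least $9\rho$.
The conjugacy class of $u$ has dimension at most $4\sum\rho_i\le8\rho$. There
are finitely many such classes, so Lemma~\ref{lem.epsilon} gives
$\varepsilon(E_8)=0$.
\end{proof}

\begin{example}\label{ex.E6}
If $\Char(k)=3$, then $\ed(E_6^{\rm ad};3)=12$.
\end{example}

\begin{proof}
Here $\Lambda$ is the root lattice. Let $w=w_1w_2w_3$ be the product of
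Coxeter elements of a subsystem $3A_2$. As before, each class in
$\Lambda/(1-w)\Lambda\simeq(\bbZ/3\bbZ)^3$ contains at most one orbit of
roots. The minimal norm of $3$ times the coweight lattice is $12$, so
$h_O\ne0$, and Lemma~\ref{lem.roots} applies. The $72$ roots occupy $24$
nonzero classes. The other two, together with $0$, form a line, whose
preimage $\Lambda'$ contains no root. Let $H\simeq\mu_3^2$ have character
group $\Lambda/\Lambda'$. Then $C^0=T$ and $C/T=W_H$.

If $g\in W_H$ has prime order $l$, then the image of $1-g$ is rationally
spanned by roots, and $l\theta\in(1-g)\Lambda\subset\Lambda'$ for any root
$\theta$ in this span. So $l=3$, and $W_H$ is a $3$-group. It contains no
conjugate of $w_1$, because $(1-w_1)\Lambda$ contains roots. A Sylow subgroup
$\bbZ/3\bbZ\wr\bbZ/3\bbZ$ of $W$ containing the $w_i$ has centre
$\langle w\rangle$, so it preserves $\Lambda'$. It acts on $\Lambda/\Lambda'$
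through a group of order at most $3$. It follows that $W_H$ is a subgroup of
order $27$ of this wreath product, different from the base group. Hence $W_H$
is nonabelian with centre $\langle w\rangle$.

Every subgroup of order $9$ of $W_H$ contains $w$. So nonzero weights have
orbits of size at least $9$, and $\delta(H)\ge18-6=12$. By
Corollary~\ref{cor.char0} the maximum is $12$, and $R(H)=18$. There are thus
two orbits of $9$ weights which restrict to a basis of $H^*$. The
corresponding extremal weight lines in simple $G$-modules span
representations $V_1,V_2$ of $C$.

An element of $C$ of order $3$ has nontrivial image in $W_H$, and it moves at
least six weights of each orbit. Its fixed space in $V_1\oplus V_2$ has
codimension at least $8>\dim C$. By Lemma~\ref{lem.epsilon},
$\varepsilon(E_6^{\rm ad})=0$.
\end{proof}

In the last example the characteristic is arbitrary. The centralizer in it
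belongs to the family of central quotients studied in~\cite{CR}.

\begin{example}\label{ex.counter}
Let $m\ge5$, $N=2^m$, and
\[ G=(\GL_2^m\times\GL_N)\big/\{(\lambda_1,\dots,\lambda_m,
   \lambda_1\cdots\lambda_m):\lambda_i\in\bbG_m\}. \]
Let $H=\mu_2^N$ be the diagonal subgroup of $\GL_N\subset G$. Then
\[ \ed(G)\le2m<2^m-3m-1\le\delta(H)\le\ed(C_G(H);2). \]
\end{example}

\begin{proof}
The projection $G\to\PGL_2^m$ has kernel $\GL_N$. Every twist of this kernel
is the unit group of a central simple algebra, so
$H^1(K,G)\to H^1(K,\PGL_2^m)$ is injective. It is also surjective, since
$(g_i)\mapsto(g_1,\dots,g_m,g_1\otimes\dots\otimes g_m)$ defines a section.
Hence $G$-torsors correspond to $m$-tuples of quaternion algebras, and
$\ed(G)\le2m$.

The group $C=C_G(H)$ is the image of $\GL_2^m\times\bbG_m^N$, of dimension
$N+3m$. Every basis of $H^*$ contains a character $\chi$ which is nontrivial
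on the scalar subgroup $\mu_2$. In a representation of $C$ on which $H$ acts
by $\chi$, the centre of each $\GL_2$ has only odd weights. The group
$(\bbZ/2\bbZ)^m$ then acts freely on the weights, so $d(\chi)\ge2^m$. Thus
$R(H)\ge2^m+N-1$. The last inequality is \cite[Theorem 6.2]{Me}.
\end{proof}

In characteristic $2$, this shows that the term $\nu(H)$ is needed in
Theorem~\ref{thm.main}(a). In characteristic zero, it shows that the
anisotropy hypothesis cannot be removed from either part of
\cite[Theorem 1.2]{Of}.

\begin{remark}\label{rem.open}
Let $L$ be a Levi subgroup of a parabolic subgroup of $G$, and suppose that
every $G$-torsor over a $p$-closed field reduces to $L$. The map
$H^1(K,L)\to H^1(K,G)$ is always injective, so $\ed(G;p)=\ed(L;p)$.
Theorem~\ref{thm.main}(b) therefore also computes $\ed(G;p)$ whenever such an
$L$ satisfies its hypothesis.

What remains is the case where the generic torsor is anisotropic modulo the
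centre but not strongly anisotropic. This does happen, for instance for
$\PGL_p$, and for $\SO_n$ when $p=2$. Part (a) holds for such groups, but it
need not be sharp, and we do not have a general formula for them.
\end{remark}

\begin{thebibliography}{SGA3}

\bibitem[BC]{BC} A. Babic, V. Chernousov, \emph{Lower bounds for essential
dimensions in characteristic $2$ via orthogonal representations}, Pacific J.
Math. {\bf 279} (2015), 37--63.

\bibitem[Ba]{Ba} S. Baek, \emph{Essential dimension of simple algebras in
characteristic $p$}, arXiv:2612.02046.

\bibitem[CR]{CR} S. Cernele, Z. Reichstein, \emph{Essential dimension and
error-correcting codes}, Pacific J. Math. {\bf 279} (2015), 155--179.

\bibitem[Ga]{Ga} S. Garibaldi, \emph{Cohomological invariants: exceptional
groups and spin groups}, Mem. Amer. Math. Soc. {\bf 200} (2009), no. 937.

\bibitem[GR]{GR} P. Gille, Z. Reichstein, \emph{A lower bound on the
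essential dimension of a connected linear group}, Comment. Math. Helv.
{\bf 84} (2009), 189--212.

\bibitem[GOY]{GOY} S. Gu, D. Ofek, J.-K. Yu, \emph{Essential $p$-dimension of
split simple algebraic groups}, arXiv:2612.07539.

\bibitem[KM]{KM} N. Karpenko, A. Merkurjev, \emph{Essential dimension of
finite $p$-groups}, Invent. Math. {\bf 172} (2008), 491--508.

\bibitem[McK]{McK} K. McKinnie, \emph{Essential dimension of generic symbols
in characteristic $p$}, Forum Math. Sigma {\bf 5} (2017); arXiv:1705.01609.

\bibitem[Me]{Me} A. Merkurjev, \emph{Essential dimension: a survey},
Transform. Groups {\bf 18} (2013), 415--481.

\bibitem[Of]{Of} D. Ofek, \emph{Lower bounds on the essential dimension of
reductive groups}, arXiv:2411.03789.

\bibitem[RV]{RV} Z. Reichstein, A. Vistoli, \emph{Essential dimension of
finite groups in prime characteristic}, C. R. Math. Acad. Sci. Paris
{\bf 356} (2018), 463--467.

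\bibitem[Se]{Se} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'emas en groupes
II}, Lecture Notes in Math. {\bf 152}, Springer, 1970.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[To]{To} B. Totaro, \emph{Essential dimension of the spin groups in
characteristic $2$}, Comment. Math. Helv. {\bf 94} (2019), 1--20.

\end{thebibliography}

\end{document}
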